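\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsthm,amsmath}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\rn{{{\rr}^n}}
\def\cl{{\mathcal L}}
\def\cn{{\mathcal N}}
\def\gz{\gamma}
\def\kz{\kappa}
\def\lz{\lambda}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\def\dom{\mathop{\mathrm{Dom}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bf On quantitative unique continuation in Gauss space
\footnotetext{2020 {\it Mathematics Subject Classification}.
Primary 35B60; Secondary 28C20, 35R15, 60H07.
\endgraf {\it Key words and phrases}.
Gauss measure space, Ornstein-Uhlenbeck operator, unique continuation,
dimension-free estimates.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12cm}\small
\noindent{\bf Abstract.}
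Let $u$ be a nonzero solution of $|\cl u|\le V|u|+W|Du|$, where $\cl$ is the
Ornstein-Uhlenbeck operator. When $V^{2/3}$ and $W^2$ are exponentially
integrable, $\ln|u|$ is shown to have moments of all orders, with bounds
independent of the dimension. This gives quantitative unique continuation from
measurable sets in Wiener space. Both exponents are sharp: if either is lowered,
a solution can vanish in a half-space. For bounded potentials, the
Carbery-Wright inequality for polynomials extends to solutions, up to an
iterated logarithm.
\end{minipage}
\end{center}

\section{Introduction and main results}

Let $1\le n\le\infty$, and give $\rn$ the Gaussian measure $\gz$, the product of
the measures $\pi^{-1/2}e^{-x_i^2}\,dx_i$. For $n=\infty$, this is the standard
model of Wiener space. Given numbers $a_i\ge1$, the
\emph{Ornstein-Uhlenbeck operator} and its gradient are
$$\cl=\sum_i a_i\Big(-\frac12\,\partial_i^2+x_i\partial_i\Big),\qquad
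D=(D_i)_i,\quad D_i=\sqrt{a_i/2}\;\partial_i .$$
The classical operator $-\frac12\Delta+x\cdot\nabla$ has all $a_i=1$. Unbounded
sequences $(a_i)$ occur, for instance, in free field Hamiltonians on a torus.
We regard $\cl$ as a self-adjoint operator in $L^2(\gz)$, with the polynomials
as a core, and write $T_t=e^{-t\cl}$. Functions may take values in a separable
Hilbert space, which we treat as real.

Much of Gaussian harmonic analysis consists in reading off pointwise properties
of a function from its semigroup extension. Thus Liu and Sj\"ogren \cite{LS}
characterized a bound for the Ornstein-Uhlenbeck Poisson integral by a
continuity condition, and found that it allows only logarithmic growth. These
are estimates from above, obtained from kernel bounds whose constants depend on
$n$. Here the extension will be used to get estimates from below, with constants
that do not depend on $n$.

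The model for such an estimate is due to Carbery and Wright \cite{CW}. Every
polynomial $u\ne0$ of degree $d\ge1$ satisfies
\begin{equation}\label{cw}
\gz\{|u|\le\varepsilon\|u\|_2\}\le Cd\,\varepsilon^{1/d},\qquad\varepsilon>0,
\end{equation}
with an absolute constant $C$. This covers the eigenfunctions of $\cl$. Once a
potential or a drift is added, the eigenfunctions are no longer polynomials,
and one knows only that
\begin{equation}\label{ineq}
|\cl u|\le V|u|+W|Du|\qquad\text{a.e.}
\end{equation}
for some measurable functions $V,\,W\ge0$.

In a fixed finite dimension there is a large theory. For $n\ge3$, $W=0$ and
$V\in L^{n/2}_{\rm loc}$, a nonzero solution cannot vanish on a set of positive
measure; see Jerison and Kenig \cite{JK} and de Figueiredo and Gossez \cite{FG}.
Quantitative results go back to Garofalo and Lin \cite{GL} and to the BMO bounds
for $\ln|u|$ of Donnelly and Fefferman \cite{DF}. Logunov and Malinnikova
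\cite{LM} proved a local analogue of \eqref{cw} for elliptic equations, and
Malinnikova and Zhu \cite{MZ} recently did so for singular potentials. These
arguments use Sobolev embeddings or subdivisions of cubes, and their constants
depend on $n$. For Ornstein-Uhlenbeck equations in finite dimension, Sun and
Wang \cite{SW} obtained strong unique continuation.

It is natural to ask which coefficients allow a lower bound independent of the
dimension. We have found no such bound in the literature, even for bounded $V$.
Our main result is the following.

\begin{thm}\label{thm1}
Let $p>2$ and $K\ge1$. Assume that $u\in\dom\cl$ satisfies \eqref{ineq}, with
$\|u\|_2=1$ and $\|\,|u|+|Du|\,\|_p\le K$, and that
\begin{equation}\label{class}
\int\exp\Big(\frac{V^{2/3}+W^2}{K}\Big)\,d\gz\le2 .
\end{equation}
Then
$$\gz\{|u|\le e^{-\lz}\}\le C\exp(-c\ln^2\lz),\qquad \lz\ge2,$$
where $C,\,c>0$ depend only on $p$ and $K$. In particular, $u\ne0$ a.e., and
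$\ln|u|\in L^q(\gz)$ for every $q<\infty$.
\end{thm}

For bounded potentials, we come close to the power law in \eqref{cw}.

\begin{thm}\label{thm2}
Let $M\ge1$. If $u\in\dom\cl$ satisfies $|\cl u|\le M|u|$ and $\|u\|_2=1$, then
$$\gz\{|u|\le e^{-M^4\lz}\}\le C\exp\Big(-\frac{c\,\lz}{\ln^2\lz}\Big),
\qquad\lz\ge2,$$
with absolute constants $C,\,c>0$.
\end{thm}

Neither exponent in \eqref{class} can be lowered, even if one asks only that
$u\ne0$ a.e.

\begin{thm}\label{thm3}
Let $n=\infty$, $a_i=1$ and $1<\kz<2$. There exist nonzero complex-valued
functions $u,\,v\in\dom\cl$ which vanish in the half-space $\{x_1\le0\}$ and
satisfy
$$|\cl u|\le V|u|,\qquad|\cl v|\le W|Dv|,\qquad\text{where}\quad
\int\exp\big(V^{\kz/3}+W^{\kz}\big)\,d\gz<\infty .$$
Moreover, $u$, $v$, $Du$ and $Dv$ belong to $L^p(\gz)$ for all $p<\infty$.
\end{thm}

\begin{rem}\rm
Theorem \ref{thm2} applies to every eigenfunction of $\cl$ plus a bounded
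measurable potential. Since vector values are allowed, it also applies to
$\nabla u$ when $a_i=1$ and $u$ is a nonconstant real solution of $\cl u=F(u)$,
with $F'$ bounded and continuous. Indeed, $\cl\nabla u=(F'(u)-1)\nabla u$.

The example $u=\sqrt2\,x_1$ shows that the decay in Theorem \ref{thm2} cannot be
faster than exponential in $\lz$. We do not know whether the factor $\ln^2\lz$
is needed, and we do not claim that the power $M^4$ is optimal. We also leave
open whether Theorem \ref{thm3} holds with real-valued functions.
\end{rem}

The proofs start from the parabolic frequency function of Poon \cite{Po}; see
also \cite{CM,SW}. The new point is that the square term usually discarded from
its monotonicity formula controls the spatial gradient of $\ln T_t|u|^2$, by an
uncertainty inequality. This takes the place of all covering arguments. The
exponent $2/3$ is the one found by Meshkov \cite{Me} and by Bourgain and Kenig
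\cite{BK} for large bounded potentials. In Wiener space, it decides whether
unique continuation holds at all.

Section 2 contains the sharpened monotonicity formula, and Section 3 draws some
consequences from it. Theorems \ref{thm1} and \ref{thm2} are proved in Section 4.
The functions of Theorem \ref{thm3} are constructed in Section 5.

\medskip

\noindent\textbf{Notation.}
The norm of $L^q(\gz)$ is $\|\cdot\|_q$, and $\Phi$ is the standard normal
distribution function. The letters $C$ and $c$ denote positive constants which
never depend on $n$ or on the $a_i$. We write $A\ls B$ for $A\le CB$, and
$A\simeq B$ for $A\ls B\ls A$.

\section{The Ornstein-Uhlenbeck frequency function}

Mehler's formula says that $T_tf(x)=\int f\,d\mu_{x,t}$, where $\mu_{x,t}$ is the
product of the Gaussian measures on $\rr$ with means $e^{-a_it}x_i$ and variances
$(1-e^{-2a_it})/2$. On polynomials,
\begin{equation}\label{alg}
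\cl|u|^2=2\,u\cdot\cl u-2|Du|^2,\quad D_i\cl=(\cl+a_i)D_i,\quad
D_iT_t=e^{-a_it}T_tD_i .
\end{equation}
We collect the known inequalities that will be used.

\begin{prop}\label{known}
Let $f\ge0$ and $t>0$.
\begin{enumerate}
\item[\rm(i)] If $1<r<q$ and $e^{2t}\ge(q-1)/(r-1)$, then $\|T_tf\|_q\le\|f\|_r$.
\item[\rm(ii)] If $0<r<1$, $q>0$ and $e^{2t}\ge(1+q)/(1-r)$, then
$\|1/T_tf\|_q\le1/\|f\|_r$. In particular, $T_tf>0$ a.e.\ unless $f=0$.
\item[\rm(iii)] If $f$ is bounded, or if $f=|u|^2$ with $u\in\dom\cl\cap L^p$ for
some $p>2$, then
$$t\,|DT_tf|^2/T_tf\le T_t(f\ln f)-T_tf\,\ln T_tf .$$
\item[\rm(iv)] If $g$ is a real Sobolev function with $|Dg|\le1$, and
$\gz\{g\le b\}\ge\Phi(z)$, then $\gz\{g\le b+r\}\ge\Phi(z+r)$ for all $r>0$.
\item[\rm(v)] For $q>1$, one has $\|\sup_{t>0}T_tf\|_q\le\frac q{q-1}\|f\|_q$.
\end{enumerate}
\end{prop}

For $a_i=1$, parts (i) and (ii) are due to Nelson \cite{Ne} and Borell \cite{Bo}.
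In general, $T_t$ is the classical operator followed by a Markov operator
preserving $\gz$, and Jensen's inequality applies. Part (iii) is the reverse
local logarithmic Sobolev inequality \cite[Theorem 5.5.2]{BGL}, and (iv) is the
Gaussian isoperimetric inequality \cite[Chapter 8]{BGL}. These statements pass
to $n=\infty$ by approximation. Part (v) is Stein's maximal theorem, with the
constant given by Rota's dilation and Doob's inequality \cite[Chapter IV]{St}.

For $0\ne u\in\dom\cl$, define the following functions of $(x,t)$:
$$H=T_t|u|^2,\qquad I=T_t|Du|^2,\qquad R=T_t|\cl u|^2,\qquad\ell=\ln H .$$
The \emph{frequency} is
$$N=\beta I/H,\qquad\text{where}\quad\beta=1-e^{-2t}.$$
By \eqref{alg},
\begin{equation}\label{DH}
D_iH=2e^{-a_it}\,T_t(u\cdot D_iu),\qquad\text{and so}\quad|DH|^2\le4HI .
\end{equation}
We put $D\ell=DH/H$. Without its term containing $D\ell$, inequality
\eqref{mono} below is a version of Poon's monotonicity formula.

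\begin{lem}\label{main}
There is a version of $H$ such that, for a.a.\ $x$, the function $H(x,\cdot)$ is
absolutely continuous on bounded intervals and
\begin{equation}\label{Ht}
|\partial_tH-2I|\le2\sqrt{HR}.
\end{equation}
Moreover, in any interval of $(0,\infty)$ where $H(x,\cdot)>0$,
\begin{equation}\label{mono}
N(x,t_1)+\int_{t_1}^{t_2}\frac{|D\ell|^2}{16(1+N)}\,dt
\le N(x,t_2)+\int_{t_1}^{t_2}\frac{\beta R}{H}\,dt
\end{equation}
for all $t_1<t_2$ outside a null set depending on $x$.
\end{lem}

\begin{proof}
Assume first that $u$ is a polynomial, and fix $(x,t)$. In this proof,
$\langle\cdot,\cdot\rangle$, $\|\cdot\|$ and adjoints refer to $L^2(\mu_{x,t})$.
Let $F=\cl u$ and $\cn=\sum_iD_i^*D_i$. Integration by parts gives
$$D_iD_j^*-D_j^*D_i=\omega_i\delta_{ij},\qquad D_i\cn-\cn D_i=\omega_iD_i,
\qquad\omega_i=\frac{a_i}{1-e^{-2a_it}} .$$
Since $a_i\ge1$,
\begin{equation}\label{omega}
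\omega_i\ge\frac1\beta,\qquad
\omega_i-a_i=\frac{a_i}{e^{2a_it}-1}\le\frac1{e^{2t}-1}=\frac{\beta'}{2\beta}.
\end{equation}
We have $H=\|u\|^2$ and $I=\langle u,\cn u\rangle$, and also
$$\|\cn u\|^2=\sum_{i,j}\|D_iD_ju\|^2+\sum_i\omega_i\|D_iu\|^2 .$$
From \eqref{alg} we get $\partial_tH=2I-2\langle u,F\rangle$, which implies
\eqref{Ht}. In the same way, using \eqref{omega},
\begin{align*}
\partial_tI&=2\sum_{i,j}\|D_iD_ju\|^2+2\sum_ia_i\|D_iu\|^2
-2\langle\cn u,F\rangle\\
&\ge2\|\cn u\|^2-2\langle\cn u,F\rangle-\frac{\beta'}\beta\,I .
\end{align*}
Let $v=\cn u-(I/H)u$, so that $\|v\|^2=\|\cn u\|^2-I^2/H$. Then
\begin{equation}\label{Nt}
\partial_tN\ge\frac{2\beta}H\big(\|v\|^2-\langle v,F\rangle\big)
\ge\frac\beta H\big(\|v\|^2-R\big).
\end{equation}

To bound $\|v\|$ from below, we argue as in the usual commutator proof of the
uncertainty principle. The commutator of $D_i$ and $\cn$ is unchanged when the
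number $I/H$ is subtracted from $\cn$. Therefore
$$\omega_i\langle u,D_iu\rangle=\langle D_i^*u,v\rangle-\langle v,D_iu\rangle .$$
Take a finite real sequence with $\sum c_i^2=1$, and let
$B=\sum c_i\omega_i^{-1}D_i$. By \eqref{omega},
$$\|Bu\|^2\le\beta^2I=\beta HN,\qquad
\|B^*u\|^2=\|Bu\|^2+H\sum_i\frac{c_i^2}{\omega_i}\le\beta H(1+N).$$
It follows that
$$\sum_ic_i\langle u,D_iu\rangle=\langle B^*u-Bu,\,v\rangle
\le2\sqrt{\beta H(1+N)}\;\|v\| .$$
Taking the supremum over $(c_i)$ and using \eqref{DH}, we obtain
$$|DH|^2\le16\,\beta H(1+N)\|v\|^2.$$
With \eqref{Nt}, this proves \eqref{mono} for polynomials.

For general $u$, choose polynomials $u_j$ which tend to $u$ in the graph norm,
with summable errors. The corresponding functions $I_j$, $R_j$, $DH_j$ and
$T_t(u_j\cdot\cl u_j)$ converge in $L^1(d\gz\,dt)$ on bounded time intervals,
again with summable errors. So for a.a.\ $x$, they converge for a.a.\ $t$ and in
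$L^1(dt)$ on bounded intervals. Integrating the formula for $\partial_tH_j$ from
$t=0$, we see that $H_j(x,\cdot)$ converges locally uniformly. The limit is the
required version of $H$, and it satisfies \eqref{Ht}. Now \eqref{mono} follows,
with Fatou's lemma on its left-hand side.
\end{proof}

\section{Auxiliary lemmas}

The first lemma is a kind of Jensen formula. It explains why the term with
$D\ell$ in \eqref{mono} is useful.

\begin{lem}\label{jensen}
Let $0\ne u\in\dom\cl$ and $T>0$, and put $Q=\int_0^T|D\ell|^2\,dt$. For $q\ge3$,
$$\big\|\ln^+(1/|u|^2)\big\|_q\le q+\big\|\ln^+(1/H(\cdot,T))\big\|_q+6q\|Q\|_q .$$
\end{lem}

\begin{proof}
Let $\varepsilon>0$, $\Psi(z)=(\ln^+(1/z))^q$ and
$m_t=\ln^+(1/(H(\cdot,t)+\varepsilon))$. If $u$ is a polynomial,
differentiation in $t$ and integration by parts give
$$\|m_0\|_q^q=\|m_T\|_q^q+\int_0^T\!\!\int\Psi''(H+\varepsilon)\,|DH|^2\,d\gz\,dt .$$
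By \eqref{DH}, the integrand is at most $C(\varepsilon,q)\,I$. The approximation
used above therefore extends this identity to all $u\in\dom\cl$. The integrand
is also at most $(qm_t^{q-1}+q^2m_t^{q-2})|D\ell|^2$.

Put $X=\|m_0\|_q$, which is finite; we may assume that $X\ge q$. By convexity,
$m_t\le T_tm_0$. Thus $\|m_T\|_q\le X$, and Proposition \ref{known}(v) bounds the
$L^q$ norm of $\sup_tm_t$ by $Xq/(q-1)$. Since $(q/(q-1))^{q-1}\le e$, H\"older's
inequality yields
\begin{align*}
X^q&\le X^{q-1}\|m_T\|_q+e\,(qX^{q-1}+q^2X^{q-2})\|Q\|_q\\
&\le X^{q-1}\big(\|m_T\|_q+6q\|Q\|_q\big).
\end{align*}
Divide by $X^{q-1}$ and let $\varepsilon\to0$.
\end{proof}

In the rest of this section, $u$ satisfies the hypotheses of Theorem \ref{thm1},
and the constants depend only on $p$ and $K$. The next lemma says that if $H$ is
not too small at one time, it is under control at all earlier times.

\begin{lem}\label{trap}
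There exist $\delta,\,s_*\in(0,1/4)$ with the following property. For
$0<s\le s_*$ there is a set $X_s$ with $\gz(X_s)\ls e^{-\delta/s}$, such that if
$x\notin X_s$ and $H(x,s)\ge e^{-\delta/s}$, then
$$\ell(x,t)\ge-\frac{50\,\delta}s\,\ln\frac{2es}t\quad\text{for }0<t\le s,
\qquad\text{and}\qquad\int_0^s|D\ell(x,t)|^2\,dt\ls s^{-2}.$$
\end{lem}

\begin{proof}
Define $r$ by $1/2=1/p+2/r$. For $k\ge1$, let
$$G_k=(V|u|+W|Du|)\,\chi_{\{V^{2/3}+W^2>Krk\}} .$$
By \eqref{class} and H\"older's inequality, $\|G_k\|_2\ls e^{-k}$. Further,
\begin{equation}\label{split}
|\cl u|^2\ls k^3|u|^2+k|Du|^2+G_k^2 .
\end{equation}
Put $h=\delta/s$. We shall take $\delta$ small and then $s_*$ small, so that $h$
is large. For $0<t\le2s$, let
$$k=k(t)=50h\ln(2es/t),\qquad w(x,t)=e^{k}\,T_t(G_k^2)(x).$$
Then $t\le\beta\le2t$, and
\begin{equation}\label{kint}
\int_0^{2s}k\,dt\ls\delta,\qquad\int_0^{2s}k^{3/2}\,dt\ls\delta h^{1/2},\qquad
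\int_0^{2s}tk^3\,dt\ls\delta^2h,
\end{equation}
with absolute constants.

Let $X_s$ be the set where $\int_0^{2s}w\,dt>1$ or $H(x,2s)>e^h$, together with
the exceptional null sets. Since $\int w\,d\gz\ls e^{-k}\le e^{-h}$, Chebyshev's
inequality gives $\gz(X_s)\ls e^{-h}$.

Fix $x\notin X_s$ with $\ell(x,s)\ge-h$, and drop $x$ from the notation. Let $J$
be the component containing $s$ of the set $\{t\in(0,2s]:\,H(t)>e^{-k(t)}\}$.
By \eqref{split},
\begin{equation}\label{RH}
R/H\ls k^3+kI/H+w\qquad\text{a.e.\ in }J .
\end{equation}
Thus $2\sqrt{R/H}\le I/H+\epsilon(t)$, where $\epsilon(t)=C(k^{3/2}+w)$. We have
$\int_0^{2s}\epsilon\,dt\le h$, by \eqref{kint} and because $h$ is large.
From \eqref{Ht} it follows that
\begin{equation}\label{lt}
I/H-\epsilon\le\partial_t\ell\le3I/H+\epsilon\qquad\text{a.e.\ in }J .
\end{equation}

The left-hand inequality shows that $\ell\ge-2h$ in $J\cap[s,2s]$. Hence
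$J\supset[s,2s]$, and $\int_s^{2s}I/H\,dt\le3h$. We can therefore choose
$t_2\in(s,2s)$, admissible in \eqref{mono}, with $N(t_2)\le12h$. Now
\eqref{mono}, \eqref{RH} and \eqref{kint} give, for a.a.\ $t_1\in J$ with
$t_1<t_2$,
$$N(t_1)+\int_{t_1}^{t_2}\frac{|D\ell|^2}{16(1+N)}\,dt
\le13h+C\int_{t_1}^{t_2}kN\,dt .$$
By Gronwall's inequality, the right-hand side is at most $13he^{C\delta}\le14h$.
The right-hand inequality in \eqref{lt} then implies
$$\ell(t)\ge-2h-42h\ln(s/t)\ge-k(t)+h,\qquad t\in J,\quad t\le s .$$
By continuity, $J=(0,2s]$, and the first assertion follows. Letting $t_1\to0$,
we also get $\int_0^s|D\ell|^2\,dt\le16(1+14h)\,14h\ls s^{-2}$.
\end{proof}

To find points where Lemma \ref{trap} applies, we use
$$f=\min(|u|^2,1),\qquad g_t=\big(t\ln(1/T_tf)\big)^{1/2}.$$
Such functions serve as approximate distance functions in the study of
small-time asymptotics; see Hino and Ram\'irez \cite{HR}. Notice that
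\begin{equation}\label{trunc}
f\le|u|^2\le A^2f+A^{2-p}|u|^p,\qquad A\ge1 .
\end{equation}

\begin{lem}\label{rough}
Let $0<t\le1$ and $q\ge1$. Then $|Dg_t|\le1/2$ and $\gz\{g_t^2\le Ct\}\ge c$.
Moreover,
$$\big\|\ln^+(1/H(\cdot,t))\big\|_q\ls q/t,\qquad
\big\|\,|D\ell(\cdot,t)|^2\big\|_q\ls q/t^2 .$$
\end{lem}

The gradient bound is meant for the truncations of $g_t$ between two positive
levels. These are Lipschitz functions of $T_tf$, and Proposition
\ref{known}(iv) will be applied to them.

\begin{proof}
Since $f\ln f\le0$, Proposition \ref{known}(iii) gives
$t|D\ln T_tf|^2\le\ln(1/T_tf)$, that is, $|Dg_t|\le1/2$. Integrating
\eqref{trunc} with a large $A$, we get $\int T_tf\,d\gz=\int f\,d\gz\ge2c$. As
$T_tf\le1$, it follows that $\gz\{T_tf\ge c\}\ge c$. This is the second claim.

Proposition \ref{known}(iv) now shows that $\|g_t^2\|_q\ls q$. The third claim
follows, since $\ln^+(1/H)\le g_t^2/t$. Finally, Proposition \ref{known}(iii) and
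Jensen's inequality for the probability measure $H^{-1}|u|^2\,d\mu_{x,t}$ yield
$$t|D\ell|^2\le\frac2{p-2}\,\ln\frac{T_t|u|^p}{H^{p/2}}
\ls\ln^+T_t|u|^p+\ln^+\frac1H .$$
The first term on the right has $L^q$ norm $O(q)$, because
$\int T_t|u|^p\,d\gz\le K^p$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\noindent{\it Proof of Theorem \ref{thm1}.}\,
Let $\delta$ and $s_*$ be as in Lemma \ref{trap}, and put $s_j=\theta^js_0$. Here
$\theta\in(0,1)$ and then $s_0\le s_*$ will be chosen small, depending only on
$p$ and $K$. Define
$$A_j=\{g_{s_j}\le\sqrt\delta\},\qquad
Y_j=X_{s_j}\cup\{T_{s_{j+1}}|u|^p>e^{\delta/s_j}\},$$
so that $\gz(Y_j)\ls e^{-\delta/s_j}$.

Let $x\in A_j\setminus Y_j$. Then $H(x,s_j)\ge T_{s_j}f(x)\ge e^{-\delta/s_j}$,
and Lemma \ref{trap} gives $H(x,s_{j+1})\ge e^{-k}$ with
$k=50\,\delta s_j^{-1}\ln(2e/\theta)$. We also have $T_{s_{j+1}}|u|^p(x)\le e^k$.
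Applying $T_{s_{j+1}}$ to \eqref{trunc} with $A^{p-2}=2e^{2k}$, we find that
$T_{s_{j+1}}f(x)\ge e^{-Ck}$. Consequently,
\begin{equation}\label{gain}
g_{s_{j+1}}^2\le C\delta\,\theta\ln(2e/\theta)\le\delta/4
\qquad\text{in }A_j\setminus Y_j,
\end{equation}
if $\theta$ is small enough.

By Lemma \ref{rough}, there is a $z_0\in\rr$ such that $\gz(A_0)\ge\Phi(z_0)$ for
every small $s_0$. Put $z_j=z_0+j\sqrt\delta/4$ for $j\ge-1$. Since
$\Phi(z_j)-\Phi(z_{j-1})\ge e^{-C(1+j^2)}$, we can fix $s_0$ so that
$$\gz(Y_j)\le\Phi(z_j)-\Phi(z_{j-1}),\qquad j\ge0 .$$
If $\gz(A_j)\ge\Phi(z_j)$, then $\gz(A_j\setminus Y_j)\ge\Phi(z_{j-1})$. In that
case, \eqref{gain} and Proposition \ref{known}(iv), with $b=r=\sqrt\delta/2$,
give $\gz(A_{j+1})\ge\Phi(z_{j+1})$. By induction, these inequalities hold for
all $j$.

Let $\nu(x)$ be the least $j$ for which $x\in A_j\setminus Y_j$. We have just
seen that $\gz\{\nu\ge j\}\ls e^{-cj^2}$. Where $\nu=j$, Lemma \ref{trap} shows
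that
$$Q:=\int_0^{s_0}|D\ell|^2\,dt\ls s_j^{-2}+\int_{s_j}^{s_0}|D\ell|^2\,dt .$$
By Lemma \ref{rough}, the $L^{2q}$ norm of the right-hand side is
$O(qs_j^{-2})$. Hence, for $q\ge3$,
$$\|Q\|_q\ls q\sum_{j\ge0}e^{-cj^2/q}\,\theta^{-2j}\le e^{Cq}.$$
Lemmas \ref{jensen} and \ref{rough} now imply
$\|\ln^+(1/|u|)\|_q\le e^{Cq}$. For large $\lz$, the theorem follows from
Chebyshev's inequality with $q=(\ln\lz)/(2C)$. For bounded $\lz$ it is trivial.
\qed

\medskip

\noindent{\it Proof of Theorem \ref{thm2}.}\,
Here all constants are absolute. For $z>0$ we have
$u=(z+\cl)^{-1}(zu+\cl u)$, and so $|u|\le(z+M)(z+\cl)^{-1}|u|$. Iterating $j$
times with $z=j/t$ and letting $j\to\infty$, we get $|u|\le e^{Mt}T_t|u|$. By
Proposition \ref{known}(i), $\|u\|_4\le e^M$. H\"older's inequality then gives
$\|u\|_1\ge e^{-2M}$.

Let $q\ge3$, and define $T$ by $e^{2T}=2(2q+1)$. For $t\ge T$, parts (i) and (ii)
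of Proposition \ref{known}, with $r=2$ and $r=1/2$, show that
$\|H(\cdot,t)\|_{2q}\le e^{2M}$ and $\|1/H(\cdot,t)\|_{2q}\le e^{4M}$. Therefore
\begin{equation}\label{late}
\|\ell(\cdot,t)\|_{2q}\ls M,\qquad t\ge T .
\end{equation}

Since $R\le M^2H$, it follows from \eqref{Ht} that $e^{2Mt}H$ is nondecreasing in
$t$. For a.a.\ $x$, it is positive at all rational $t>0$, and thus at all $t>0$.
Further, $\partial_t\ell\ge2N-2M$. We average \eqref{mono} over $t_2\in(T,T+1)$
and obtain, for a.a.\ $t_1<T$,
$$N(x,t_1)+\int_{t_1}^T\frac{|D\ell|^2}{16(1+N)}\,dt\le A(x),$$
where
$$A(x)=\tfrac12\big(\ell(x,T+1)-\ell(x,T)\big)+M+M^2(T+1).$$
Thus $\int_0^T|D\ell|^2\,dt\le16A(1+A)$, and $\|A\|_{2q}\ls M^2\ln q$ by
\eqref{late}. Lemma \ref{jensen} yields
$$\|\ln^+(1/|u|)\|_q\ls M^4q\ln^2q,\qquad q\ge3 .$$
It remains to apply Chebyshev's inequality with $q=c\lz/\ln^2\lz$.
\qed

\section{An example of a solution vanishing in a half-space}

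We prove Theorem \ref{thm3}. Now $\cl=-\frac12\Delta+x\cdot\nabla$ in
$\rr^\infty$, and the letters of the preceding sections are free for new use.
Fix $\kz'\in(\kz,2)$ and an integer $d$ such that
\begin{equation}\label{d}
\kz\,(1+d/2)<d-2 .
\end{equation}
Constants may depend on these numbers.

The solution will have size roughly $\exp(-x_1^{-d})$. As in the constructions of
Alinhac \cite{Al} and Meshkov \cite{Me}, it is glued from approximate solutions
in a sequence of layers. Such fast decay requires a large potential. We confine
this potential to the very small set where an auxiliary variable $y$ is not
close to $0$. The following lemma provides $y$, which imitates an
Ornstein-Uhlenbeck variable with a strong drift.

\begin{lem}\label{fast}
Let $a\ge1$ be an integer, $b>0$ and $A,\,A'\ge1$. There is a smooth real
function $y$ of finitely many variables such that
$$\gz\{|y|\ge b\}\le e^{-ab^2},\qquad
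\int\exp\big(A\,(P^{\kz'}+Q^{A'})\big)\,d\gz\le2 .$$
Here $e_1=\cl y-ay$, $e_2=|\nabla y|^2-1$ and
$$P=|e_1|+|\cl e_1|,\qquad Q=|e_2|+|\cl e_2|+|\nabla e_1|+|\nabla e_2| .$$
\end{lem}

\begin{proof}
Let $f_0$ be the Hermite polynomial of degree $a$ in one variable, with
$\|f_0'\|_2=1$. Then $\cl f_0=af_0$ and $\|f_0\|_2^2=1/(2a)$. Cut $f_0$ off
smoothly far from the origin, subtract the mean, and renormalize. This gives a
bounded function $f$ with mean $0$ and $\|f'\|_2=1$. Its norm is as close as we
like to that of $f_0$, and for $\varphi=\cl f-af$ the norms $\|\varphi\|_2$,
$\|\varphi'\|_2$ and $\|\cl\varphi\|_2$ are as small as we like.

Take $y=m^{-1/2}\sum_{j=1}^mf(x_j)$ and let $m\to\infty$. Then $Q$ is uniformly
bounded, and it tends to $\|\varphi'\|_2$ in measure, by the law of large
numbers. The functions $y$, $e_1$ and $\cl e_1$ are normalized sums of independent
bounded variables with mean $0$. They are uniformly subgaussian, and they
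converge jointly in law to Gaussian variables with variances $\|f\|_2^2$,
$\|\varphi\|_2^2$ and $\|\cl\varphi\|_2^2$. Since $\kz'<2$, the integral in the
lemma tends to a number close to $1$. Also, $\gz\{|y|\ge b\}$ tends to a number
close to $\mathrm{erfc}(b\sqrt a)<e^{-ab^2}$.
\end{proof}

For each $k\ge k_0$, with $k_0$ large, we write
$$h=2^{-k},\qquad\lz=h^{-d},\qquad\tau=\lz/h,\qquad a=\lz/h^2 .$$
Let $y_k$ be given by Lemma \ref{fast} with this $a$ and $b=h^2$. The numbers
$A=A_k$ and $A'$ will be fixed in Step 5. We also reserve a pair of coordinates
$\xi_k=(\xi_{k,0},\xi_{k,1})$. The variables $r=x_1$, $y_k$ and $\xi_k$, for
$k\ge k_0$, are made to depend on disjoint sets of coordinates. Put $\sigma=r/h$
and $\eta=y_k/h$.

\medskip

\noindent{\it Step 1: The phases.}\,
For $1/2\le\sigma\le2$, let $\phi_0(\sigma)=-\sigma^{-d}(1+\log_2^2\sigma)$. Then
$\phi_0'>0$, and
\begin{equation}\label{profile}
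\lz\phi_0=-r^{-d}\big(1+(k+\log_2r)^2\big).
\end{equation}
Consider polynomials $\phi$ in $(\eta,h)$ whose coefficients are smooth complex
functions of $\sigma$, and set
$$\mathcal P(\phi)=\phi_\sigma^2+\phi_\eta^2-2\eta\phi_\eta
+h^d(\phi_{\sigma\sigma}+\phi_{\eta\eta}-2h^2\sigma\phi_\sigma).$$
For $\phi=\phi_0+i\eta\phi_0'$, this polynomial has no constant term. Suppose that
$\mathcal P(\phi)$ has no terms of degree less than $j\ge1$. Adding $\eta\pi$ to
$\phi$, with $\pi$ homogeneous of degree $j$, changes $\mathcal P(\phi)$ by
$2i\phi_0'\,\partial_\eta(\eta\pi)$ plus terms of higher degree. So $\pi$ can be
chosen to remove the terms of degree $j$.

After finitely many steps, we have a $\phi$ for which $\mathcal P(\phi)$ has no
terms of degree less than $2d+4$. For $|\eta|\le3h$, then, $\mathcal P(\phi)$ and
its derivatives of order at most two in $(\sigma,\eta)$ are $O(\tau^{-2})$, and
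$$|\mathrm{Re}\,\phi-\phi_0|\le C_0h^2,\qquad|\phi_\eta|\simeq1 .$$
Take a smooth real function $\omega$, equal to $-C_0-1$ in $[-1,1]$ and to
$C_0+1$ outside $(-2,2)$. For all real $\eta$, define
$$\psi=\phi_0+h^2\omega(\eta/h),\qquad
\mu=(\psi_\sigma^2+\psi_\eta^2-2\eta\psi_\eta)^{1/2}\simeq1 .$$

\noindent{\it Step 2: The function $v$.}\,
Choose real $\chi,\,\vartheta\in C_c^\infty(-1,1)$ such that $0\le\chi\le1$,
$\chi=1$ in $[-2/3,2/3]$ and $\sum_{\nu\in\mathbb Z}\vartheta(\cdot-\nu)^2=1$.
For $r>0$, let
$$v_k=\chi(\log_2\sigma)\Big[\chi\Big(\frac\eta{3h}\Big)e^{\lz\phi}
+e^{\lz\psi}\sum_{\nu\in\mathbb Z}\vartheta(\sqrt\lz\,\mu-\nu)\,
e^{i\nu\sqrt\lz\,\xi_{k,\nu}/h}\Big],$$
where the index $\nu$ of $\xi_{k,\nu}$ is taken modulo $2$. With one more unused
coordinate $\xi_*$, define
$$v=\zeta(2^{k_0}r)\,e^{i\xi_*}+\sum_{k\ge k_0}v_k\quad\text{for }r>0,
\qquad v=0\quad\text{for }r\le0 .$$
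Here $\zeta$ is smooth, vanishes in $(-\infty,1]$ and equals $1$ in
$[\sqrt2,\infty)$. Clearly $v\ne0$.

\medskip

\noindent{\it Step 3: Estimates in a layer.}\,
In $\Omega_k=\{2^{-k-1}<r\le2^{-k}\}$ we have $v=v_k+v_{k+1}$. For the moment,
regard $v$ as a function of the free variables $r$, $y=(y_k,y_{k+1})$ and
$\xi=(\xi_k,\xi_{k+1})$, and let $\partial^\alpha$ denote derivatives in them.
For any function $f$ of these variables, the chain rule gives
\begin{equation}\label{chain}
\cl f=\cl_0f+\sum_l\big(e_1\partial_{y_l}f-\tfrac12e_2\,\partial_{y_l}^2f\big),
\end{equation}
where
$$\cl_0=-\tfrac12\Delta_{r,y,\xi}+r\partial_r+\xi\cdot\nabla_\xi
+\sum_lay_l\partial_{y_l}.$$
The sums are over $l=k,\,k+1$, and $a$, $e_1$, $e_2$ are those belonging to $y_l$.

Let $\rho_k'$ be the modulus of the first term of $v_k$, and let
$\rho_k''=\chi(\log_2\sigma)e^{\lz\psi}$. Put $\rho=\sum_l(\rho_l'+\rho_l'')$ and
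$$E=\bigcup_l\{|y_l|\ge4^{-l}\},\qquad
\Lambda=1+|\xi|+\tau\big(h^{-1}\sqrt\lz+|\xi|\big)\mathbf 1_E .$$
We claim that in $\Omega_k$,
\begin{align}
|\partial^\alpha v|&\ls\tau^{|\alpha|}\rho,&&|\alpha|\le4,\label{e1}\\
|\partial^\alpha\cl_0v|&\ls\tau^{|\alpha|}\Lambda\rho,&&|\alpha|\le2,\label{e2}\\
|\nabla_yv|+|\nabla_\xi v|&\gs\tau\rho,&&|\nabla_\xi v|\ge c_k>0 .\label{e3}
\end{align}

We first dispose of the cut-offs $\chi$. If $\chi(l+\log_2r)\ne1$ for one value
of $l$, then $|l+\log_2r|>2/3$, while the corresponding quantity for the other
value is less than $1/3$. By \eqref{profile}, the exponentials occurring in $v_l$
are then at most $e^{-c\lz}\rho$. For $2h\le|\eta|\le3h$, we have
$|e^{\lz\phi}|\le e^{-\lz h^2}e^{\lz\psi}$. Since $e^{-\lz h^2}$ is smaller than
any fixed power of $h$, the terms where some $\chi$ is differentiated satisfy
\eqref{e1} and \eqref{e2}.

Each derivative $\partial$ of the other factors costs at most $C\tau$. More
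precisely, the derivatives of order $j$ of $\vartheta(\sqrt\lz\mu-\nu)$ in
$(\sigma,\eta)$ are $O(\lz^{j/2})$. This proves \eqref{e1}.

For \eqref{e2}, it is enough to consider $v_k$. Its first term is handled by the
identity $\cl_0e^{\lz\phi}=-\frac12\tau^2\mathcal P(\phi)e^{\lz\phi}$. When
$\cl_0$ acts on the term with index $\nu$, the leading contributions combine to
the factor
$$\frac{\nu^2\lz}{2h^2}-\frac{\tau^2\mu^2}2=O(\lz^{3/2}h^{-2}),$$
because $|\nu-\sqrt\lz\mu|<1$. The drift in $\xi$ gives a factor $O(\tau|\xi|)$,
and all other contributions are $O(\lz^{3/2}h^{-2})\rho_k''$. Each further
derivative costs at most $C\tau$, so \eqref{e2} holds in $E$. Outside $E$ we have
$|\eta|<h$, hence $\rho_k''\le e^{-\lz h^2}\rho_k'$, and \eqref{e2} holds there
too.

At each point at most two values of $\nu$ occur in $v_l$, and they have different
parity. Thus $|\nabla_\xi v|\simeq\tau(\rho_k''+\rho_{k+1}'')\ge c_k$. Since also
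$|\partial_{y_l}v|\ge c\tau\rho_l'-C\tau\rho_l''$, we get \eqref{e3}.

\medskip

\noindent{\it Step 4: The function $u$ and the coefficients.}\,
We return to functions on $\rr^\infty$. By \eqref{e3},
$$G:=|\nabla v|^2=|\partial_rv|^2+|\nabla_\xi v|^2
+\sum_l(1+e_2)|\partial_{y_l}v|^2$$
is positive in each $\Omega_k$. In the remaining region
$\Omega_*=\{r>2^{-k_0}\}$, with $\xi=(\xi_{k_0},\xi_*)$, we likewise have
$|\nabla_\xi v|\ge c>0$. For $r>0$, we can therefore define
$$Z=\frac{\cl v}G,\qquad g=Z\bar v,\qquad u=ve^{g},$$
and we let $u=0$ for $r\le0$. With the bilinear dot product,
$\nabla v\cdot\nabla g=\cl v+\bar v\,\nabla v\cdot\nabla Z$. Hence
$$\cl u=e^g\big(-\bar v\,\nabla v\cdot\nabla Z+v\,\cl g
-\tfrac12v\,\nabla g\cdot\nabla g\big).$$
Thus $|\cl u|\le V|u|$ and $|\cl v|=W|Dv|$ for $r>0$, where
$$V=|\nabla v||\nabla Z|+|\cl g|+|\nabla g|^2,\qquad
W=\sqrt2\,|\cl v|/|\nabla v| .$$
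We set $V=W=g=0$ for $r\le0$, and $S=V^{1/3}+W+|g|$.

\medskip

\noindent{\it Step 5: Integrability.}\,
In $\Omega_k$, let $P$ and $Q$ be the sums over $l=k,\,k+1$ of the quantities in
Lemma \ref{fast}, and put $B_k=\{P+Q>\tau^{-2}\}$. We use the pointwise quantity
$$[f]=|f|+\tau^{-1}|\nabla f|+(\tau^2+\tau|\xi|)^{-1}|\cl f| ,$$
which satisfies
\begin{equation}\label{rules}
[f_1f_2]\ls[f_1][f_2],\qquad[1/f]\ls[f]^2/|f|^3 .
\end{equation}

The $y_l$ derivatives of $v$ and $\cl_0v$ vanish unless $|ay_l|\ls\tau$. In
$\Omega_k\setminus B_k$, it thus follows from \eqref{chain}--\eqref{rules} that
$$[v]\ls\rho,\qquad[\cl v]\ls\Lambda\rho,\qquad[G]\ls\tau^2\rho^2\ls G .$$
So $\rho\,[Z]+[g]\ls\Lambda/\tau^2$, and consequently
$$V\ls\Lambda(1+|\xi|/\tau)+\Lambda^2/\tau^2,\qquad W\ls\Lambda/\tau .$$
Since $\tau\le(h^{-1}\sqrt\lz)^2$, this implies
$$S\ls1+|\xi|+h^{-1}\sqrt\lz\;\mathbf 1_E\qquad\text{in }\Omega_k\setminus B_k .$$
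The variables $r$, $y$ and $\xi$ are independent, and $\gz(E)\le2e^{-\lz h^2}$ by
Lemma \ref{fast}. In view of \eqref{d},
\begin{equation}\label{good}
\int_{\Omega_k\setminus B_k}e^{S^\kz}d\gz
\ls h\Big(1+\exp\big(Ch^{-\kz(1+d/2)}-h^{2-d}\big)\Big)\ls2^{-k}.
\end{equation}

In $B_k$, a rough estimate will do. The rules \eqref{rules} also hold for
$$[f]_*=|f|+|\nabla f|+(1+|\xi|+P)^{-1}|\cl f| .$$
Let $C_k$ denote constants which depend on $k$ but not on the choice of the
functions $y_l$. Throughout $\Omega_k$, we have $G\ge1/C_k$ and
$$[v]_*+[G]_*\le C_k(1+Q)^3,\qquad[\cl v]_*\le C_k(1+|\xi|+P)(1+Q)^2 .$$
Hence $V^{1/2}$, $W$ and $|g|$, and so also $S$, are at most
$C_k(1+|\xi|+P)(1+Q)^{m}$, with an absolute $m$. By Young's inequality, there is
an $A'$ independent of $k$ such that
$$2S^\kz\le C_k\big(1+|\xi|^{\kz'}+P^{\kz'}+Q^{A'}\big)\qquad\text{in }\Omega_k .$$
We use this $A'$ in Lemma \ref{fast}.

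By independence, $\int_{\Omega_k}e^{2S^\kz}d\gz$ stays bounded as
$A_k,\,A_{k+1}\to\infty$, whereas $\gz(B_k)\to0$. By the Cauchy-Schwarz
inequality, the integral of $e^{S^\kz}$ over $\Omega_k\cap B_k$ is at most
$2^{-k}$ as soon as $A_k$ and $A_{k+1}$ exceed a number depending only on $k$.
The same rough estimate holds in $\Omega_*$, and makes $e^{S^\kz}$ integrable
there if $A_{k_0}$ is large. Each $A_k$ is thus subject to only two lower bounds,
and we choose it accordingly. Together with \eqref{good}, this gives
$$\int e^{S^\kz}\,d\gz<\infty ,$$
and so the integrability of $V$ and $W$ stated in Theorem \ref{thm3}.

Since $\kz>1$, the functions $V$, $W$, $|\nabla g|$ and $e^{|g|}$ belong to every
$L^p(\gz)$ with $p<\infty$. In $\Omega_k$ we have $\rho\le e^{-c\lz}$ and
$|v|+|\nabla v|\ls\tau\rho(1+Q)$, and $\|Q\|_p$ is bounded uniformly in $k$. So
for each $p$, the $L^p(\Omega_k,\gz)$ norms of $u$, $\nabla u$ and $\cl u$ are
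$O(e^{-c\lz})$. Their norms in $L^p(\Omega_*,\gz)$ are finite.

The function $\zeta(2^kr)u$ is smooth and depends on finitely many variables, and
both it and its pointwise image under $\cl$ are in $L^2(\gz)$. It belongs to
$\dom\cl$, because in finite dimension $\cl$ is essentially self-adjoint on
$C_c^\infty$. The estimates just found show that it converges in the graph norm
as $k\to\infty$. Hence $u\in\dom\cl$, and $\cl u$ is the pointwise expression of
Step 4 for $r>0$ and vanishes for $r\le0$. The same argument applies to $v$, and
Theorem \ref{thm3} follows.
\qed

\end{document}
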